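\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}
\def\R{\mathbb R}
\def\a{\alpha}
\def\g{\gamma}
\def\d{\delta}
\def\e{\varepsilon}
\def\f{\varphi}
\def\l{\lambda}
\def\p{\partial}
\def\cC{\mathcal C}
\def\cD{\mathcal D}
\def\cI{\mathcal I}
\def\cK{\mathcal K}
\def\Spec{\operatorname{Spec}}
\def\Res{\operatorname{Res}}
\def\Im{\operatorname{Im}}

\title{On the spectral rigidity of triaxial ellipsoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A Riemannian metric is spectrally rigid if it admits no non-trivial deformation preserving the Laplace spectrum. We prove that the surface of almost every triaxial ellipsoid is spectrally rigid among smooth metrics on the two-sphere that share its three reflection symmetries. The ellipsoid need not be nearly round, and the deformed metrics need not be analytic or integrable. For every triaxial ellipsoid we prove that such a deformation is trivial to infinite order. The central step is to continue the separated equations to complex values of both spectral parameters: the resulting poles yield an expansion in squares of eigenfunctions.
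\end{abstract}

\maketitle

\section{Introduction}

The \emph{spectrum} $\Spec(g)$ of a closed Riemannian surface is the list of eigenvalues of $-\Delta_g$, repeated according to multiplicity. A family of metrics $g_t$ is \emph{isospectral} if this list does not depend on $t$. The metric $g_0$ is \emph{spectrally rigid} if all isospectral families starting from it consist of metrics isometric to $g_0$.

Heat invariants settle the rigidity question in constant curvature. Guillemin and Kazhdan \cite{GK} proved rigidity in negative curvature, using the hyperbolicity of the geodesic flow. Much less is known in variable positive curvature; see the survey \cite{Z2}. In this article we consider the classical example of such a surface, Jacobi's ellipsoid.

Let $\cC=\{\a\in\R^3:0<\a_1<\a_2<\a_3\}$. For $\a\in\cC$, the ellipsoid
$$E_\a=\{z\in\R^3:\ z_1^2/\a_1+z_2^2/\a_2+z_3^2/\a_3=1\}$$
is parametrized by $z_i=\sqrt{\a_i}\,\omega_i$, where $\omega$ ranges over the unit sphere $S^2$. Its metric becomes
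$$g_\a=\a_1\,d\omega_1^2+\a_2\,d\omega_2^2+\a_3\,d\omega_3^2 .$$
The geodesic flow of $g_\a$ is integrable and its Laplacian separates.

\subsection{Integrable systems and spectral rigidity}

The planar counterpart of $E_\a$ is the elliptic billiard. For it, Hezari and Zelditch \cite{HZ1} proved the following.

\medskip
\noindent{\bf Theorem (Hezari--Zelditch).} {\it A smooth isospectral deformation of an ellipse, through smooth domains having the symmetries of the ellipse, is trivial to infinite order.}
\medskip

They later showed that ellipses of small eccentricity are determined by their spectrum \cite{HZ2}. Local results for ellipses of large eccentricity are due to Kaloshin and Sorrentino \cite{KS} and to Koval \cite{Ko}. Popov and Topalov \cite{PT} proved rigidity of certain symmetric billiard tables lying on $E_\a$; there the boundary moves and the metric is fixed. In all these works the unknown is a function of one variable. The same is true of the results of Br\"uning--Heintze \cite{BH} and Zelditch \cite{Z1}, which compare surfaces of revolution with one another.

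On a closed surface the unknown is a function of two variables. The closest result that we know is due to Henheik, Kaloshin, Li and Vig \cite{HKLV}. They consider conformal isospectral deformations of generic Liouville metrics on the torus, and prove that those which are affine in the parameter are trivial. For analytic Liouville metrics, they also prove that deformations which are analytic in the parameter, with trigonometric polynomials as Taylor coefficients, remain Liouville. Their argument uses closed geodesics without conjugate points, and an ellipsoid has none.

\medskip
\noindent{\bf Question.} {\it Is the triaxial ellipsoid spectrally rigid?}
\medskip

This is the closed-surface version of the problem posed for ellipses in \cite[\S5.1]{Z2}. To our knowledge it has been open even infinitesimally and in the presence of symmetries. We study it in the following class.

\begin{definition}
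A metric or a function on $S^2$ is \emph{symmetric} if it is invariant under the three reflections $\omega_i\mapsto-\omega_i$. For a symmetric metric $g$, we denote by $\Spec^+(g)$ the Dirichlet spectrum of the hemisphere $S_+=\{\omega_2>0\}$. It is the part of $\Spec(g)$ carried by eigenfunctions that are odd in $\omega_2$.
\end{definition}

\begin{maintheorem}
For Lebesgue almost every $\a\in\cC$ the following hold.
\begin{itemize}
\item[(i)] Let $g_t$, $t\in[0,1]$, be an isospectral family of smooth symmetric metrics, continuous in the $C^\infty$ topology, with $g_0=g_\a$. Then every $g_t$ is isometric to $g_\a$.
\item[(ii)] There exist $k=k(\a)$ and $\e=\e(\a)>0$ such that every smooth symmetric metric $g$ with $\|g-g_\a\|_{C^k}<\e$ and $\Spec^+(g)=\Spec^+(g_\a)$ is isometric to $g_\a$.
\end{itemize}
\end{maintheorem}

With no exceptional set, we obtain the analogue of the Hezari--Zelditch theorem.

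\begin{theorem}\label{thm:all}
Let $\a\in\cC$ be arbitrary.
\begin{itemize}
\item[(i)] A continuous symmetric function that is orthogonal to the square of every eigenfunction of $g_\a$ vanishes identically.
\item[(ii)] Let $g_t$, $|t|<1$, be an isospectral family of symmetric metrics, smooth in $(t,\omega)$, with $g_0=g_\a$. Then there is a smooth family of diffeomorphisms $\Phi_t$ such that $\Phi_t^*g_t-g_\a$ vanishes to infinite order at $t=0$. If $g_t$ is real analytic in $(t,\omega)$, then $\Phi_t^*g_t=g_\a$ for all $t$.
\end{itemize}
\end{theorem}

\begin{remark}
The symmetry assumption is essential to our method, because the squares of the separated eigenfunctions are themselves symmetric. The Question remains open for non-symmetric deformations. We also do not know whether $\Spec^+$ can be replaced by $\Spec$ in part (ii) of the Main Theorem.
\end{remark}

\begin{remark}
The set of full measure is defined by a polynomial lower bound on the gaps of $\Spec^+(g_\a)$; see Theorem \ref{thm:gap}. For earlier work on simplicity of the spectrum, see \cite{HJ} for generic ellipses and solid ellipsoids, and \cite{EK} for low eigenvalues of nearly round ellipsoidal surfaces.
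\end{remark}

\subsection{An application to surfaces in space}

\begin{corollary}
Let $F_t:S^2\to\R^3$ be a $C^\infty$-continuous family of smooth embeddings that commute with the three reflections, with $F_0(\omega)=(\sqrt{\a_i}\,\omega_i)_i$. Suppose that the surfaces $F_t(S^2)$ are isospectral. For almost every $\a$ they are all congruent to $E_\a$. This holds for every $\a$ if $F_t$ is real analytic in $(t,\omega)$.
\end{corollary}

\begin{proof}
The induced metrics are symmetric, so they are isometric to $g_\a$ by the theorems above. By Cohn-Vossen's theorem, isometric closed surfaces of positive curvature in $\R^3$ are congruent.
\end{proof}

\subsection{Organization of the article}
Section \ref{sec:setting} introduces coordinates and reduces the problem to conformal perturbations. Section \ref{sec:outline} describes the strategy, which is carried out in Sections \ref{sec:pres}--\ref{sec:proof}. Three technical lemmas are proved in Appendices \ref{app:res}--\ref{app:sep}.

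\section{Notation and Setting}\label{sec:setting}

The letters $c,C$ denote positive constants that may depend on $\a$. In Section \ref{sec:gap} and Appendix \ref{app:sep} they are uniform for $\a$ in compact subsets of $\cC$.

\subsection{Ellipsoidal coordinates}
Let $P(s)=\prod_i(s-\a_i)$. Each octant of $S^2$ is parametrized by $u\in[\a_1,\a_2]$ and $v\in[\a_2,\a_3]$ through
$$\omega_i^2=\frac{(\a_i-u)(\a_i-v)}{\prod_{l\ne i}(\a_i-\a_l)},\qquad
g_\a=\frac{v-u}{4}\Big(\frac{u\,du^2}{P(u)}-\frac{v\,dv^2}{P(v)}\Big).$$
Put
$$x=\int_u^{\a_2}\sqrt{\frac{s}{4P(s)}}\,ds,\qquad y=\int_{\a_2}^v\sqrt{\frac{-s}{4P(s)}}\,ds .$$
The octant becomes a rectangle $Q=[0,a]\times[0,b]$, the map $Q\to S^2$ is smooth, and
$$g_\a=\rho\,(dx^2+dy^2),\qquad \rho=v-u=f_1(x)+f_2(y),$$
where $f_1=\a_2-u$ and $f_2=v-\a_2$. The corner $(0,0)$, where $\rho$ vanishes, is an umbilic.

We have $u_x^2=4P(u)/u$ and $v_y^2=-4P(v)/v$, and the zeros of $P$ are simple. Hence $f_1$ extends to a smooth function, even about $0$ and about $a$, and
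\begin{equation}\label{eq:f}
f_1(x)\ge cx^2,\qquad c\min(x,a-x)\le f_1'(x)\le Cx\qquad\text{on }[0,a].
\end{equation}
The same holds for $f_2$ on $[0,b]$. By reflection, the open rectangle $(0,2a)\times(0,2b)$ parametrizes $S_+$. We identify symmetric functions with functions on $Q$ and write
$$\langle U,h\rangle=\int_{S_+}Uh\,dA=4\int_Q Uh\rho\,dx\,dy .$$

\subsection{Separation of variables}\label{sub:sep}
The following facts are standard; compare \cite{V}. For $\l,\mu\in\mathbb C$, let $X$ and $Y$ solve
\begin{equation}\label{eq:XY}
X''=(\mu-\l f_1)X,\qquad Y''=-(\mu+\l f_2)Y,
\end{equation}
with $X(0)=Y(0)=0$ and $X'(0)=Y'(0)=1$. Define the entire functions
$$d_1(\l,\mu)=X(a)X'(a)=\tfrac12X(2a),\qquad d_2(\l,\mu)=Y(b)Y'(b)=\tfrac12Y(2b).$$
For real $\l$, the zeros of $d_1(\l,\cdot)$ and $d_2(\l,\cdot)$ are real and simple. We denote them by $\mu_1(\l)>\mu_2(\l)>\cdots$ and $\nu_1(\l)<\nu_2(\l)<\cdots$ respectively. They satisfy
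\begin{equation}\label{eq:slopes}
\mu_m'=\frac{\int f_1X^2}{\int X^2}\in(0,\max f_1],\qquad \nu_n'=-\frac{\int f_2Y^2}{\int Y^2}\in[-\max f_2,0).
\end{equation}

For each pair $j=(m,n)$, the equation $\mu_m(\l)=\nu_n(\l)$ has exactly one solution $\l_j>0$. The corresponding product $XY$, normalized in $L^2(S_+)$, is a Dirichlet eigenfunction $\f_j$ with eigenvalue $\l_j$. Expanding an arbitrary Dirichlet eigenfunction in the variable $x$ shows that the $\f_j$ form an orthonormal basis of $L^2(S_+)$. Every complex common zero of $d_1$ and $d_2$ produces a Dirichlet eigenfunction, so it is one of the points $(\l_j,\mu_m(\l_j))$. By \eqref{eq:slopes} and the implicit function theorem, $\l_j$ and $\f_j$ depend smoothly on $\a$, even where eigenvalues cross.

Define $\g_j$ by $\mu_m(\l_j)=\l_j(\a_2-\g_j)$. Then
\begin{equation}\label{eq:gamma}
\p_x^2\f_j=-\l_j(\g_j-u)\f_j,\qquad \p_y^2\f_j=-\l_j(v-\g_j)\f_j .
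\end{equation}
The Dirichlet conditions force $\a_1<\g_j<\a_3$.

From now on, ``eigenvalue'' means an element of $\Spec^+(g_\a)$. By Weyl's law there are $O(r)$ eigenvalues below $r$. For an eigenvalue $\l$ we put
$$\d(\l)=\min\{1,\ |\l-\l_j|\ :\ \l_j\neq\l\}.$$

\subsection{Reduction to conformal perturbations}

\begin{lemma}\label{lem:unif}
For each smooth symmetric metric $g$ there are a diffeomorphism $\Phi_g$ preserving $S_+$ and a smooth symmetric function $U_g$ such that
$$\Phi_g^*g=(1+U_g)g_\a,\qquad U_{g_\a}=0.$$
The map $g\mapsto U_g$ is continuous from $C^{k+1}$ to $C^k$ for every $k\ge1$. For a family of metrics that is smooth, or real analytic, in $(t,\omega)$, the families $\Phi_g$ and $U_g$ have the same regularity.
\end{lemma}

\begin{proof}
Uniformize $g$ and $g_\a$. In both cases the group generated by the reflections becomes a finite group of conformal maps of the round sphere. It is therefore conjugate into $O(3)$, and then to the group of coordinate reflections. So there is a conformal map $\Phi_g:(S^2,g_\a)\to(S^2,g)$ commuting with the reflections.

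After composing with reflections, we may assume that $\Phi_g$ fixes the three vertices of the positive octant. Then $\Phi_g^{-1}$ is the solution of the Beltrami equation of $g$ normalized at these points. This solution depends continuously on the Beltrami coefficient, from $C^{k,1/2}$ to $C^{k+1,1/2}$, and inherits smooth or analytic dependence on parameters \cite{AB,ES}.
\end{proof}

\begin{lemma}\label{lem:odd}
Along a continuous isospectral family of symmetric metrics, $\Spec^+$ is constant.
\end{lemma}

\begin{proof}
The $n$-th Dirichlet eigenvalue of $S_+$ is continuous in $t$, and it takes values in the discrete set $\Spec(g_0)$.
\end{proof}

\section{Outline of the proof}\label{sec:outline}

\subsection{A scheme for the flat square}
Consider a membrane $[0,\pi]^2$ with density $1+U$, where $U$ is symmetric about both midlines. This model was studied by Barcilon \cite{Ba}. To first order, isospectrality requires $U$ to be orthogonal to all the functions $\sin^2mx\,\sin^2ny$. Their mixed derivatives are $mn\sin 2mx\,\sin2ny$, and these form an orthogonal basis on $[0,\pi/2]^2$. Hence $U=0$.

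To go beyond first order one must control the quadratic errors. These contain the gaps between eigenvalues as small denominators.

\subsection{The scheme for ellipsoids}
The proof has four steps.

\smallskip
\noindent{\bf Step 1} ({\it Preservation of eigenvalues}). In Section \ref{sec:pres} we show that if $(1+U)g_\a$ has the same $\Spec^+$ as $g_\a$, then each $\langle U,\f_j^2\rangle$ is quadratically small in $U$.

\smallskip
\noindent{\bf Step 2} ({\it Completeness}). In Section \ref{sec:exp} we expand test functions in the squares $\f_j^2$. The functions $\p_x\p_y\f_j^2$ are eigenvectors of a non-selfadjoint operator pencil, whose resolvent is a contour integral in the separation constant $\mu$. This integral is singular only where two poles pinch the contour, and that happens at the eigenvalues.

\smallskip
\noindent{\bf Step 3} ({\it Gaps}). In Section \ref{sec:gap} we show that $\nabla_\a\l_j$ determines $\g_j$, up to a small error. Consequently high eigenvalue branches cross transversally, and the gaps are bounded below polynomially for almost every $\a$.

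\smallskip
\noindent{\bf Step 4} ({\it Interpolation}). In Section \ref{sec:proof} we combine the first three steps into a quadratic bound on a weak norm of $U$, and deduce that $U=0$.

\smallskip
The combination of a complete system of modes, a quadratic estimate and interpolation is the scheme used for billiards by Avila, De Simoi and Kaloshin \cite{ADK} and by Kaloshin and Sorrentino \cite{KS}. In \cite{KS}, too, completeness is obtained by studying complex singularities, though of different objects. Completeness of squared eigenfunctions in one dimension goes back to Borg \cite{Bo}, and proofs by contour integration are familiar from soliton theory \cite{Ka}. Our formula for the inverse of a sum of commuting operators is that of Da Prato and Grisvard \cite{DG}. Everything we need from these methods is proved below.

\section{Preservation of eigenvalues}\label{sec:pres}

\begin{proposition}\label{prop:quad}
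Let $U>-1$ be a smooth symmetric function such that $\Spec^+((1+U)g_\a)=\Spec^+(g_\a)$. Then, for all $j$,
$$|\langle U,\f_j^2\rangle|\le C\,\l_j^3\,\d(\l_j)^{-1}\|U\|_\infty^2 .$$
\end{proposition}

\begin{proof}
Let $T$ be the inverse of the positive Dirichlet Laplacian of $(S_+,g_\a)$, and let $K=T^{1/2}UT^{1/2}$. The Dirichlet eigenvalues of $(1+U)g_\a$ are the reciprocals of the eigenvalues of $T+K$. So the selfadjoint operators $T$ and $T+K$ have the same spectrum.

The distance $\eta$ from $1/\l_j$ to the rest of this spectrum is at least $c\,\d(\l_j)\l_j^{-2}$. Let $\Pi$ and $\Pi'$ be the eigenprojections of $T$ and $T+K$ at $1/\l_j$. On the circle of radius $\eta/2$ about $1/\l_j$, both resolvents are bounded by $2/\eta$. Hence $\|\Pi-\Pi'\|\le2\|K\|/\eta$.

From $\Pi T=\Pi/\l_j$ and $(T+K)\Pi'=\Pi'/\l_j$ we get $\Pi K\Pi'=0$. Therefore
$$\|\Pi K\Pi\|=\|\Pi K(\Pi-\Pi')\|\le2\|K\|^2/\eta .$$
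Since $\langle K\f_j,\f_j\rangle=\l_j^{-1}\langle U,\f_j^2\rangle$ and $\|K\|\le C\|U\|_\infty$, the claim follows.
\end{proof}

\section{Expansion in squares of eigenfunctions}\label{sec:exp}

In this section $L^2$ spaces are taken with respect to Lebesgue measure. We write $J_x=\int_0^x$, $J_y=\int_0^y$ and $\Delta_0=\p_x^2+\p_y^2$.

\subsection{The recursion operators}
If $X''=qX$, then $Z=X^2$ satisfies $Z'''=4qZ'+2q'Z$. We therefore introduce the operators
$$A_1(\l)=-\tfrac14\p_x^2-\l\big(f_1+\tfrac12f_1'J_x\big),\qquad A_2(\l)=-\tfrac14\p_y^2-\l\big(f_2+\tfrac12f_2'J_y\big)$$
on $L^2(0,a)$ and $L^2(0,b)$, with domain $H^2\cap H^1_0$. If $d_1=0$, then $(X^2)'$ lies in the kernel of $A_1(\l)+\mu$. If $d_2=0$, then $(Y^2)'$ lies in the kernel of $A_2(\l)-\mu$. Put
$$R_1(\l,\mu)=(A_1(\l)+\mu)^{-1},\qquad R_2(\l,\mu)=(A_2(\l)-\mu)^{-1}.$$

\begin{lemma}\label{lem:res}
The operator $R_i$ exists if and only if $d_i\ne0$. Moreover:
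\begin{itemize}
\item[(a)] We have
$$R_1F=E_1F+\frac{\ell_1(F)}{d_1}(X^2)',\qquad R_2F=E_2F+\frac{\ell_2(F)}{d_2}(Y^2)',$$
where the bounded operators $E_i$ and the bounded functionals $\ell_i$ are entire in $(\l,\mu)$.
\item[(b)] Let $\Im\l>0$. The bound
$$\|R_i\|\le C(1+|\l|+|\mu|)^6(1+|\Im\l|^{-1})^2$$
holds for $i=1$ when $\Im\mu\le0$, and for $i=2$ when $\Im\mu\ge0$.
\item[(c)] There is $C_0$ with the following property. If $\mu$ is at distance $D\ge C_0(1+|\l|)$ from $(-\infty,0]$, then $\|R_1\|\le2/D$. The same holds for $R_2$, with $[0,\infty)$ in place of $(-\infty,0]$.
\end{itemize}
\end{lemma}

The proof is in Appendix \ref{app:res}. On $L^2(Q)$, consider
$$A(\l)=A_1(\l)\otimes I+I\otimes A_2(\l)=-\tfrac14\Delta_0-\l M,\qquad M=\rho+\tfrac12f_1'J_x+\tfrac12f_2'J_y .$$

\subsection{Singularities of the resolvent}
If $\l\in\mathbb C$ is not an eigenvalue, then $d_1(\l,\cdot)$ and $d_2(\l,\cdot)$ have no common zero. By Lemma \ref{lem:res}(c), their zeros lie within a bounded distance of the negative and the positive half-axis respectively.

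Choose a simple path $\Gamma$ from $-i\infty$ to $+i\infty$, vertical outside a compact set, that leaves the zeros of $d_1$ on its left and those of $d_2$ on its right. Define
\begin{equation}\label{eq:R}
R(\l)=\frac1{2\pi i}\int_\Gamma R_1(\l,\mu)\otimes R_2(\l,\mu)\,d\mu .
\end{equation}
The integrand is $O(|\mu|^{-2})$ at the ends of $\Gamma$. So the integral converges, does not depend on $\Gamma$, and is holomorphic in $\l$.

\begin{proposition}\label{prop:R}
The function $R$ has the following properties.
\begin{itemize}
\item[(i)] $R(\l)A(\l)V=V$ for every smooth $V$ vanishing on $\p Q$.
\item[(ii)] $\|R(\l)\|\le C(1+|\l|)^{13}(1+|\Im\l|^{-1})^4$ for $\l\notin\R$.
\item[(iii)] At an eigenvalue $\l_*$, the function $R$ has at most a simple pole. The range of its residue lies in the span of $\{\p_x\p_y\f_j^2:\l_j=\l_*\}$, and
$$\|\Res_{\l_*}R\|\le C\l_*^{13}\d(\l_*)^{-3}.$$
\item[(iv)] There are radii $r_n\in[n,n+1]$ such that $\|R(\l)\|\le Cn^{17}$ on $|\l|=r_n$.
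\end{itemize}
\end{proposition}

\begin{proof}
(i) Writing $A=(A_1+\mu)\otimes I+I\otimes(A_2-\mu)$, we get
$$(R_1\otimes R_2)AV=(R_1\otimes I)V+(I\otimes R_2)V.$$
Take $\Gamma$ to lie on the imaginary axis outside a compact set, and truncate it symmetrically. To the right of $\Gamma$, the first term is holomorphic and equals $V/\mu+O(|\mu|^{-2})$. To the left of $\Gamma$, the second term is holomorphic and equals $-V/\mu+O(|\mu|^{-2})$. Closing the path by a half-circle on the appropriate side shows that each term contributes $V/2$.

(ii) By complex conjugation we may assume $\Im\l>0$. Let $r=2C_0(1+|\l|)$, and let $\Gamma$ be the polygonal path
$$-r-i\infty\ \to\ -r\ \to\ r\ \to\ r+i\infty .$$
By Lemma \ref{lem:res}(b), the zeros of $d_1$ lie in the open upper half-plane and those of $d_2$ in the open lower one. Together with (c), this shows that $\Gamma$ is admissible.

On the part of $\Gamma$ where $|\Im\mu|\le r$, each factor is covered by (b) or by (c), and this part has length $4r$. On the rest of $\Gamma$, both factors are at most $2/|\Im\mu|$. This proves (ii).

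(iii) For $\l=\l_*$, choose $\Gamma$ so that all zeros of $d_1$ are on its left and the remaining zeros of $d_2$ are on its right. With this fixed path, the integral in \eqref{eq:R} is holomorphic near $\l_*$. For $\l\ne\l_*$ close to $\l_*$, it differs from $R(\l)$ by the residues at the simple zeros $\mu=\nu_n(\l)$, where $j=(m,n)$ runs over the indices with $\l_j=\l_*$.

By Lemma \ref{lem:res}(a), such a residue is the tensor product of $R_1(\l,\nu_n(\l))$ with a holomorphic rank-one operator whose range is spanned by $(Y^2)'$. By \eqref{eq:slopes}, the function $d_1(\l,\nu_n(\l))$ has a simple zero at $\l_*$. So the pole in $\l$ is at most simple, and the range of its residue is spanned by $(X^2)'(Y^2)'$.

For the bound we use the following observation. Let $r\in\R$, and let $\Psi$ be holomorphic on $|\l-r|\le2\eta$, with $\|\Psi\|\le B|\Im\l|^{-4}$ on the boundary circle. Then
\begin{equation}\label{eq:max}
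\|\Psi(\l)\|\le CB\eta^{-4}\qquad\text{for }|\l-r|\le\eta .
\end{equation}
Indeed, $|(\l-r)^2-4\eta^2|=4\eta|\Im\l|$ on the boundary circle, so it suffices to apply the maximum principle to $((\l-r)^2-4\eta^2)^4\Psi$.

Now take $\Psi=(\l-\l_*)R(\l)$, $r=\l_*$ and $\eta=\d(\l_*)/4$. By (ii) we may take $B=C\l_*^{13}\eta$, which gives the bound on the residue.

(iv) By Weyl's law we can choose $r_n\in[n,n+1]$ at distance at least $4\eta$ from all eigenvalues, with $\eta=c/n$. Use \eqref{eq:max} within distance $\eta$ of $\pm r_n$, and (ii) on the rest of the circle.
\end{proof}

\subsection{Completeness}
Let $\cD$ be the space of functions $h\in C^\infty(Q)$ such that:
\begin{itemize}
\item $h$ vanishes near the sides $x=0$ and $y=0$;
\item all normal derivatives of $h$ of odd order vanish on the sides $x=a$ and $y=b$.
\end{itemize}
For $h\in\cD$, the function $h_{xy}$ vanishes on $\p Q$ and $h=J_xJ_yh_{xy}$.

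\begin{lemma}\label{lem:goursat}
There is a linear map $L:\cD\to\cD$ such that
$$M\,(Lh)_{xy}=-\tfrac14\Delta_0h_{xy}.$$
For every $k$ there are $N$ and $C$ such that $\|Lh\|_{C^k}\le C\|h\|_{C^N}$ for all $h\in\cD$.
\end{lemma}

The proof is in Appendix \ref{app:goursat}.

\begin{proposition}\label{prop:exp}
Let $h\in\cD$. For each eigenvalue $\l$ there is a function $h_\l$ in the span of $\{\f_j^2:\l_j=\l\}$ such that
$$h=\lim_{n\to\infty}\sum_{\l<r_n}h_\l\qquad\text{uniformly on }Q,$$
where the sum is over distinct eigenvalues. For every integer $l\ge1$ there are $N$ and $C$, independent of $h$ and $\l$, such that
\begin{equation}\label{eq:coeff}
\|h_\l\|_\infty\le C\,\l^{13-l}\,\d(\l)^{-3}\|h\|_{C^N}.
\end{equation}
\end{proposition}

\begin{proof}
Put $V_i=(L^ih)_{xy}$ and $W_i(\l)=R(\l)MV_i$. Each $V_i$ vanishes on $\p Q$, and $A(\l)V_i=M(V_{i+1}-\l V_i)$. By Proposition \ref{prop:R}(i), $V_i=W_{i+1}-\l W_i$. Iterating,
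\begin{equation}\label{eq:iter}
W_0(\l)=-\sum_{i<l}\l^{-i-1}V_i+\l^{-l}W_l(\l).
\end{equation}

Take $l=19$ and integrate over $|\l|=r_n$. By Proposition \ref{prop:R}(iv), the last term contributes $O(1/n)$. The function $W_0$ is regular at $0$, since $0$ is not an eigenvalue. Hence
$$V_0=-\lim_{n\to\infty}\sum_{\l<r_n}\Res_\l W_0\qquad\text{in }L^2(Q).$$

Apply the bounded operator $J_xJ_y:L^2(Q)\to C^0(Q)$, and set $h_\l=-J_xJ_y\Res_\l W_0$. We have $J_xJ_y\p_x\p_y\f_j^2=\f_j^2$, so $h_\l$ lies in the required span by Proposition \ref{prop:R}(iii). Finally, \eqref{eq:iter} gives $\Res_\l W_0=\l^{-l}(\Res_\l R)MV_l$ for every $l$. So \eqref{eq:coeff} follows from Proposition \ref{prop:R}(iii) and Lemma \ref{lem:goursat}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:all}]
Suppose that $W$ is continuous and symmetric, and that $\langle W,\f_j^2\rangle=0$ for all $j$. By Proposition \ref{prop:exp}, $W$ is orthogonal to every smooth function compactly supported in the interior of $Q$. Hence $W=0$. The $\f_j$ extend by odd reflection to eigenfunctions on $S^2$, so this proves (i).

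For (ii), write $\Phi_t^*g_t=(1+U_t)g_\a$ as in Lemma \ref{lem:unif}. If $U_t$ does not vanish to infinite order at $t=0$, then $U_t=t^nW+O(t^{n+1})$ with $n\ge1$ and $W\ne0$. By Lemma \ref{lem:odd} and Proposition \ref{prop:quad}, $\langle U_t,\f_j^2\rangle=O(t^{2n})$ for each $j$. Thus $\langle W,\f_j^2\rangle=0$ for all $j$, which is a contradiction. In the analytic case, vanishing to infinite order gives $U_t\equiv0$.
\end{proof}

\section{Gaps between eigenvalues}\label{sec:gap}

\begin{definition}
We call $\a\in\cC$ \emph{Diophantine} if, for all but finitely many indices $j$, we have $|\l_j-\l_{j'}|\ge\l_j^{-4}$ for every $j'\ne j$.
\end{definition}

\begin{theorem}\label{thm:gap}
Almost every $\a\in\cC$ is Diophantine.
\end{theorem}

Fix a closed cube $\cK\subset\cC$. All estimates in this section are uniform in $\a\in\cK$ and in the indices.

\subsection{Variation of the axes}
Put $e_{ij}=-\a_i\,\p\l_j/\p\a_i$.

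\begin{lemma}\label{lem:stress}
We have
$$\sum_ie_{ij}=\l_j,\qquad e_{ij}\ge-C,\qquad |\nabla_\a\l_j|\le C\l_j,\qquad|\nabla_\a\g_j|\le C .$$
\end{lemma}

\begin{proof}
The first relation holds because $\l_j$ is homogeneous of degree $-1$ in $\a$. Under a variation $\dot g$ of the metric,
$$\dot\l_j=-\int\dot g(\nabla\f_j,\nabla\f_j)\,dA+\frac12\int(\operatorname{tr}\dot g)\big(|\nabla\f_j|^2-\l_j\f_j^2\big)\,dA .$$
Since $|\nabla\f_j|^2-\l_j\f_j^2=\frac12\Delta(\f_j^2)$, the second term equals $\frac14\int\f_j^2\,\Delta(\operatorname{tr}\dot g)\,dA$. Taking $\dot g=\a_i\,d\omega_i^2\ge0$ gives $e_{ij}\ge-C$. The third relation follows from the first two.

For the last one, rescale $[0,a]$ to $[0,1]$. The first variation formula for the first equation in \eqref{eq:XY}, at fixed $\l=\l_j$, gives
$$|\nabla_\a\mu_m|\le C\big(\|X'\|^2/\|X\|^2+\l_j\big)\le C\l_j .$$
Combine this with \eqref{eq:slopes}, the bound on $\nabla_\a\l_j$ and the definition of $\g_j$.
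\end{proof}

\subsection{A virial identity}
For a bounded smooth function $F$ on $[0,\infty)$, consider the finite-part integral
$$\cI[F]=\int_0^\infty\big(F(\tau)-F(0)\big)\,\tau^{-3/2}\,d\tau .$$
For $\g>0$ define
$$B(\tau)=\Big(\frac{\prod_i(\tau+\a_i)}{1+\tau/\g}\Big)^{1/2},\qquad \xi_i(\a,\g)=\cI\Big[\frac{B}{\tau+\a_i}\Big].$$
The $\xi_i$ are smooth, because $B$ grows linearly in $\tau$. The value $B(0)$ does not depend on $\g$, while $\p_\g B>0$ for $\tau>0$. Hence
\begin{equation}\label{eq:mono}
\p_\g\xi_i>0\qquad(i=1,2,3).
\end{equation}

\begin{proposition}\label{prop:virial}
For all $j$ we have $\big|\sum_i\xi_i(\a,\g_j)\,e_{ij}\big|\le C$.
\end{proposition}

\begin{proof}
Freeze $\a$ and $\g=\g_j$, and write $\l=\l_j$ and $\f=\f_j$. For $s>0$ put
$$p(s)=\cI\Big[\frac{sB}{\tau+s}\Big],\qquad p[s,r]=\frac{p(s)-p(r)}{s-r},\qquad \beta(s)=2p'(s)+\frac{p(s)}s-\sum_ip[s,\a_i].$$
We first claim that
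\begin{equation}\label{eq:ode}
\beta(s)=-p[s,\g].
\end{equation}
Indeed,
$$p[s,r]=\cI\Big[\frac{\tau B}{(\tau+s)(\tau+r)}\Big],\qquad \frac{2B'}B=\sum_i\frac1{\tau+\a_i}-\frac1{\tau+\g}.$$
With $F=B/(\tau+s)$, it follows that
$$\beta(s)+p[s,\g]=\cI\Big[\frac{2\tau B}{(\tau+s)^2}+\frac B{\tau+s}-\frac{2\tau B'}{\tau+s}\Big]=\cI[F-2\tau F'].$$
The last expression equals $-2\big[\tau^{-1/2}(F-F(0))\big]_0^\infty=0$, which proves \eqref{eq:ode}.

Now move the parameters by $\a_i(t)=\a_i+tp(\a_i)$. Since $p(\a_i)=\a_i\xi_i$, the resulting derivative of the eigenvalue is $\dot\l=-\sum_i\xi_ie_{ij}$.

Identify the coordinate rectangles of the two ellipsoids by applying $s\mapsto s+tp(s)$ to both $u$ and $v$. Up to $O(t^2)$, this multiplies $dx^2$ by $1+t\beta(u)$, multiplies $dy^2$ by $1+t\beta(v)$, and adds $t(p(v)-p(u))$ to $\rho$. Put $w=(\beta(v)-\beta(u))/2$. Differentiating the Rayleigh quotient on $(0,2a)\times(0,2b)$ gives
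$$\dot\l=\iint\Big\{w(\f_x^2-\f_y^2)-\l\Big(p(v)-p(u)+\rho\,\frac{\beta(u)+\beta(v)}2\Big)\f^2\Big\}\,dx\,dy .$$
By \eqref{eq:gamma} and integration by parts,
$$\iint w(\f_x^2-\f_y^2)=\iint\Big\{\l w\,(2\g-u-v)+\frac{w_{xx}-w_{yy}}2\Big\}\f^2 .$$
The total coefficient of $\l\f^2$ is therefore
$$\beta(u)(u-\g)-\beta(v)(v-\g)-p(v)+p(u),$$
and this vanishes by \eqref{eq:ode}.

Finally, let $\psi(s)=(4P/s)\beta''+(2P/s)'\beta'$. Then $\p_x^2\beta(u)=\psi(u)$ and $\p_y^2\beta(v)=-\psi(v)$. Hence
$$\dot\l=\frac14\iint\big(\psi(v)-\psi(u)\big)\f^2\,dx\,dy .$$
This is bounded, because $|\psi(v)-\psi(u)|\le C\rho$ and $\iint\rho\f^2=1$.
\end{proof}

\subsection{Transversality}
The next lemma is proved in Appendix \ref{app:sep}.

\begin{lemma}\label{lem:sep}
If $j\ne j'$, $|\l_j-\l_{j'}|\le1$ and $\l_j$ is large enough, then $|\g_j-\g_{j'}|\ge c\l_j^{-5/6}$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
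Let $\Lambda$ be large. For $j\ne j'$, put $D=\l_j-\l_{j'}$ and
$$\Sigma_{jj'}=\{\a\in\cK:\ \Lambda\le\l_j\le2\Lambda,\ |D|\le\Lambda^{-4}\}.$$
Divide $\cK$ into $O(\Lambda^3)$ cubes of side comparable to $1/\Lambda$. Consider a cube containing a point $\a^0\in\Sigma_{jj'}$. Write $\g_l^0=\g_l(\a^0)$ for $l\in\{j,j'\}$, and let $Z\in\R^3$ be the constant vector with components $\a_i^0\,\xi_i(\a^0,\g_j^0)$.

By Lemma \ref{lem:stress}, throughout this cube we have
$$\l_l\ge c\Lambda,\qquad e_{il}=O(\Lambda),\qquad\g_l=\g_l^0+O(1/\Lambda).$$
Together with Proposition \ref{prop:virial}, this gives
$$Z\cdot\nabla\l_l=-\sum_i\xi_i(\a,\g_j^0)e_{il}+O(1)=\sum_i\big(\xi_i(\a,\g_l^0)-\xi_i(\a,\g_j^0)\big)e_{il}+O(1).$$
For $l=j$ the right-hand side is $O(1)$. For $l=j'$, by \eqref{eq:mono}, it equals
$$(\g_{j'}^0-\g_j^0)\sum_i\theta_ie_{ij'}+O(1),\qquad c\le\theta_i\le C .$$
Lemma \ref{lem:stress} gives $\sum_i\theta_ie_{ij'}\ge c\Lambda$. By Lemma \ref{lem:sep} applied at $\a^0$, we conclude that
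$$|Z\cdot\nabla D|\ge c\Lambda^{1/6}-C\ge1$$
on the whole cube.

Since $|Z|\le C$, integration along lines parallel to $Z$ shows that $\Sigma_{jj'}$ meets the cube in a set of measure $O(\Lambda^{-4}\Lambda^{-2})$. Summing over the cubes gives $|\Sigma_{jj'}|=O(\Lambda^{-3})$.

If $\Sigma_{jj'}$ is not empty, then $\l_j$ and $\l_{j'}$ are $O(\Lambda)$ at the centre of $\cK$, because $|\nabla\log\l_l|\le C$. By Weyl's law there are $O(\Lambda^2)$ such pairs. So the union of the sets $\Sigma_{jj'}$ has measure $O(\Lambda^{-1})$. Take $\Lambda=2^n$, apply the Borel--Cantelli lemma, and cover $\cC$ by countably many cubes.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}

We first treat conformal perturbations.

\begin{lemma}[{\bf Isolation Lemma}]\label{lem:iso}
Let $\a$ be Diophantine. There are $k$ and $\e_0>0$ such that the following holds. If $U$ is smooth and symmetric, $\|U\|_{C^k}<\e_0$ and $\Spec^+((1+U)g_\a)=\Spec^+(g_\a)$, then $U=0$.
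\end{lemma}

\begin{proof}
Put $\e=\|U\|_\infty$. Since $\a$ is Diophantine, $\d(\l)\ge c\l^{-4}$ for all eigenvalues, and only finitely many eigenvalues are multiple.

Let $h$ be smooth and compactly supported in the interior of $Q$. In Proposition \ref{prop:exp} we can write
$$h_\l=\sum_{\l_j=\l}c_j\f_j^2,\qquad\sum_{\l_j=\l}|c_j|\le C\|h_\l\|_\infty .$$
For a simple eigenvalue this holds because $c_j=\langle h_\l,1\rangle$. For each of the finitely many others, choose a basis of the span among the $\f_j^2$ and use the equivalence of norms.

Proposition \ref{prop:quad} and \eqref{eq:coeff} with $l=34$ now give
$$|\langle U,h\rangle|\le C\e^2\|h\|_{C^N}\sum_\l\l^{-21}\,\l^{12}\,\l^{7}\le C\e^2\|h\|_{C^N},$$
where the series converges by Weyl's law. Since $h$ vanishes near $(0,0)$ and $\rho\ge c(x^2+y^2)$, Taylor's formula gives $\|h/\rho\|_{C^N}\le C\|h\|_{C^{N'}}$ for some $N'$. Replacing $h$ by $h/\rho$, we obtain
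\begin{equation}\label{eq:weak}
\Big|\int_QUh\,dx\,dy\Big|\le C\e^2\|h\|_{C^{N'}} .
\end{equation}

Let $k=N'+2$. Fix $\chi\in C_c^\infty((0,1)^2)$ with integral $1$ and with vanishing moments of orders $1,\dots,k-1$. Given $(x_0,y_0)\in Q$ and $r<\min(a,b)/2$, we can choose the signs so that
$$\chi_r(x,y)=r^{-2}\chi\big(\pm(x-x_0)/r,\ \pm(y-y_0)/r\big)$$
is supported in the interior of $Q$. Taylor's formula gives
$$\Big|U(x_0,y_0)-\int U\chi_r\Big|\le Cr^k\|U\|_{C^k}.$$
Applying \eqref{eq:weak} to $\chi_r$ and taking the supremum over $(x_0,y_0)$, we find
$$\e\le C_1\big(\e^2r^{-k}+r^k\|U\|_{C^k}\big).$$
Suppose that $\e>0$. If $\e_0$ is small we may take $r^k=2C_1\e$, and this yields $\|U\|_{C^k}\ge1/(4C_1^2)$. That is impossible when $\e_0\le1/(4C_1^2)$.
\end{proof}

\subsection{Conclusion of the proof}
By Theorem \ref{thm:gap} we may assume that $\a$ is Diophantine. Let $k$ and $\e_0$ be as in Lemma \ref{lem:iso}.

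For (ii), let $g$ be sufficiently $C^{k+1}$-close to $g_\a$. By Lemma \ref{lem:unif}, $\|U_g\|_{C^k}<\e_0$, and $(1+U_g)g_\a$ has the same $\Spec^+$ as $g$. Lemma \ref{lem:iso} gives $U_g=0$, that is, $\Phi_g^*g=g_\a$.

For (i), Lemma \ref{lem:odd} shows that $\Spec^+(g_t)=\Spec^+(g_\a)$ for all $t$. The curve $t\mapsto U_{g_t}$ is continuous in $C^k$. So the set $\{t:U_{g_t}=0\}$ is closed, and it is open by Lemma \ref{lem:iso}. It contains $0$, hence it is all of $[0,1]$.\qed

\appendix

\section{Proof of Lemma \ref{lem:res}}\label{app:res}

We treat $R_1$; for $R_2$, replace $\mu$ by $-\mu$. Part (c) follows from a Neumann series, since $A_1(0)$ is positive and selfadjoint and $\|A_1(\l)-A_1(0)\|\le C|\l|$.

\smallskip
\noindent{\it Proof of (a).} Put $q=\mu-\l f_1$. In terms of $Z=J_xV$, the equation $(A_1+\mu)V=F$ reads
$$Z'''-4qZ'-2q'Z=-4F,\qquad Z(0)=Z'(0)=Z'(a)=0 .$$
Let $S(\cdot,t)$ solve $S_{xx}=qS$ with $S(t,t)=0$ and $S_x(t,t)=1$. The Cauchy kernel of the third-order equation is $S^2/2$. The solutions satisfying the conditions at $0$ are therefore $-2\int_0^xS^2F\,dt$ plus multiples of $X^2$.

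If $d_1\ne0$, the condition at $a$ selects exactly one of them, namely $Z(x)=\int_0^aK(x,t)F(t)\,dt$ with
$$K(x,t)=\frac{2X(x)^2S(a,t)S_x(a,t)}{d_1}-2\cdot\mathbf 1_{t<x}\,S(x,t)^2 .$$
This kernel is continuous, so $R_1$ has kernel $\p_xK$. This proves (a). If $d_1=0$, we have already seen that $A_1+\mu$ is not injective.

\smallskip
\noindent{\it Proof of (b).} Let $H=-\p_x^2+q$ on $[0,a]$, with the Dirichlet condition at $0$ and either the Dirichlet or the Neumann condition at $a$. Put $\Theta=1+\sup|q|$.

By assumption, $\Im q\le-(\Im\l)f_1$. If $Hw=F$, the imaginary and real parts of $\int F\bar w$ give
$$(\Im\l)\int f_1|w|^2\le\|F\|\|w\|,\qquad\|w'\|^2\le\|F\|\|w\|+\Theta\|w\|^2 .$$
Since $w(0)=0$, \eqref{eq:f} gives
$$\|w\|^2\le\eta^2\|w'\|^2+C\eta^{-2}\int f_1|w|^2\qquad\text{for all }\eta>0.$$
Choosing $\eta^2=1/(2\Theta)$, we find that $H$ is invertible, with $\|H^{-1}\|\le C\Theta(1+|\Im\l|^{-1})$. In particular $d_1\ne0$.

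Let $H_0=-\p_x^2$ with the same boundary conditions. The kernel of $H_0^{-1}$ and its first derivatives are bounded, and
$$H^{-1}=H_0^{-1}-H_0^{-1}qH_0^{-1}+H_0^{-1}qH^{-1}qH_0^{-1}.$$
So the Green function $G$ of $H$ satisfies
\begin{equation}\label{eq:green}
|G|+|\p_xG|\le C\Theta^3(1+|\Im\l|^{-1}).
\end{equation}
The derivative of $G(x,x)$ is the sum of the two one-sided limits of $\p_xG$ on the diagonal, so it obeys the same bound.

The Green functions for the two conditions at $a$ are
$$G^D=\frac{X(x)S(a,t)}{X(a)}-\mathbf 1_{t<x}S,\qquad G^N=\frac{X(x)S_x(a,t)}{X'(a)}-\mathbf 1_{t<x}S .$$
Therefore
$$K=2G^DG^N+2\cdot\mathbf 1_{t<x}\,S\,(G^D+G^N).$$
For $t<x$, either Green function has the form $G=X(t)\tilde X(x)$, where $\tilde X''=q\tilde X$ and $X'\tilde X-X\tilde X'=1$. Then $S(x,t)=X(x)\tilde X(t)-X(t)\tilde X(x)$, and so
$$S(x,t)G(x,t)=G(x,x)G(t,t)-G(x,t)^2 .$$
Thus, on each side of the diagonal, $K$ is a quadratic expression in values of $G^D$ and $G^N$. Now (b) follows from \eqref{eq:green}.\qed

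\section{Proof of Lemma \ref{lem:goursat}}\label{app:goursat}

Put $F=-\frac14\Delta_0h_{xy}$ and $\sigma_i=f_i'/(2\rho)$. We must solve the Goursat problem
\begin{equation}\label{eq:goursat}
w_{xy}+\sigma_1w_y+\sigma_2w_x=F/\rho,\qquad w=0\ \text{ near }\{xy=0\}.
\end{equation}
For some $\eta>0$, the function $F$ is supported in $\{x\ge\eta,\ y\ge\eta\}$, where the coefficients are smooth. Successive approximation gives a unique smooth solution $w$, which is supported in the same set. Define $Lh=w$.

\smallskip
\noindent{\it Boundary conditions.} The function $\rho$ is even about $x=a$ and $f_1'$ is odd about $x=a$. All $x$-derivatives of $F$ of even order vanish on $x=a$.

Suppose that the odd $x$-derivatives of $w$ of order less than $2i+1$ vanish on $x=a$. Multiply \eqref{eq:goursat} by $\rho$, apply $\p_x^{2i}$, and set $x=a$. The function $W(y)=\p_x^{2i+1}w(a,y)$ then satisfies
$$\rho W'+\tfrac12f_2'W=0 .$$
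It vanishes for small $y$, so it vanishes identically. Induction on $i$, and the same argument on $y=b$, show that $w\in\cD$.

\smallskip
\noindent{\it Estimates.} Call a quantity depending on $h$ \emph{negligible} if for every $n$ it is bounded by $C(xy)^n\|h\|_{C^N}$, with $C$ and $N$ independent of $h$. It suffices to show that all derivatives of $w$ are negligible.

By Taylor's formula, all derivatives of $F$ are negligible. Each derivative of $1/\rho$, $\sigma_1$ and $\sigma_2$ is bounded by a constant times a negative power of $xy$. Moreover, \eqref{eq:f} gives
$$|\sigma_1|\le C/x,\qquad|\sigma_2|\le C/y .$$
Consequently the operators $\sigma_1J_x$, $\sigma_2J_y$, $J_x\sigma_1$ and $J_y\sigma_2$ have norm at most $C/n$ with respect to the norm $\sup|V|/(xy)^n$. This norm is finite on bounded functions that vanish near $\{xy=0\}$.

The function $V=w_{xy}$ satisfies $V+\sigma_1J_xV+\sigma_2J_yV=F/\rho$. Taking $n$ large, we see that $V$ is negligible. Hence so are $w$, $w_x$ and $w_y$.

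Suppose that all derivatives of $w$ of order at most $k$ are negligible, where $k\ge1$. Differentiating \eqref{eq:goursat} $k-1$ times shows that the mixed derivatives of order $k+1$ are negligible. Next, applying $\p_x^k$ to \eqref{eq:goursat} shows that $W=\p_x^{k+1}w$ satisfies $W_y+\sigma_2W=F_1$, with $F_1$ negligible. So $W+J_y\sigma_2W=J_yF_1$, and $W$ is negligible. The same argument applies to $\p_y^{k+1}w$, which completes the induction.\qed

\section{Proof of Lemma \ref{lem:sep}}\label{app:sep}

Write $j=(m,n)$, $j'=(m',n')$ and $\l=\l_j$. Assume $m\ne m'$; the case $n\ne n'$ is symmetric. By \eqref{eq:slopes} and the definition of $\g_j$, both $\mu_m(\l)$ and $\mu_{m'}(\l)$ are $O(\l)$, and
$$\l(\g_j-\g_{j'})=\mu_{m'}(\l)-\mu_m(\l)+O(1).$$
So it suffices to show that consecutive zeros of $d_1(\l,\cdot)$ of size $O(\l)$ differ by at least $c\l^{1/6}$.

Dirichlet and Neumann eigenvalues interlace. Hence one of these two zeros, $\mu^D$, has $X(a)=0$, and the other, $\mu^N$, has $X'(a)=0$. Let $X_D$ and $X_N$ be the corresponding solutions, normalized in $L^2(0,a)$. Green's formula gives $(\mu^D-\mu^N)\int X_DX_N=X_D'(a)X_N(a)$, so
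\begin{equation}\label{eq:wr}
|\mu^D-\mu^N|\ge|X_D'(a)X_N(a)| .
\end{equation}

Let $X$ be either of these solutions, and consider the energy
$$\mathcal E=(X')^2+(\l f_1-\mu)X^2.$$
It satisfies $\mathcal E(0)\ge0$, $\ \mathcal E'=\l f_1'X^2\ge0$ and $\int_0^a\mathcal E=2\|X'\|^2$. By \eqref{eq:f}, it follows that
$$\mathcal E(a)\ge c\Big(\|X'\|^2+\l\int_0^a\min(x,a-x)X^2\,dx\Big).$$
On the other hand, for small $\eta>0$ we have the elementary inequality
$$1=\|X\|^2\le C\eta^2\|X'\|^2+C\eta^{-1}\int_0^a\min(x,a-x)X^2\,dx .$$
Taking $\eta=\l^{-1/3}$, we obtain $\mathcal E(a)\ge c\l^{2/3}$.

For $X_D$ this says that $X_D'(a)^2\ge c\l^{2/3}$. For $X_N$ it gives $X_N(a)^2\ge c\l^{-1/3}$, because $\l f_1(a)-\mu^N=O(\l)$. By \eqref{eq:wr}, $|\mu^D-\mu^N|\ge c\l^{1/6}$.\qed

\end{document}
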